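# Anomalous dissipation for the unforced Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth finite-energy initial datum on $\mathbb R^2\times\mathbb T$ whose three-dimensional Navier–Stokes solutions, with no force, dissipate all but an arbitrarily small fraction of their energy by time $1$, along a set of viscosities tending to zero. With strongly convergent initial data, the same holds as $\nu\to0$ without restriction. These flows satisfy Kolmogorov's $4/5$ law with nonzero flux, up to an arbitrarily small relative error.

## 1. Introduction

Let $\Omega=\mathbb R^2\times\mathbb T$, where $\mathbb T=\mathbb R/\mathbb Z$, and consider
$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0.\tag{NS}$$
The zeroth law of turbulence asserts that
$$\mathcal E_\nu=\nu\int_0^1\|\nabla u^\nu\|_2^2\,dt$$
can stay bounded away from zero as $\nu\to0$. The initial data must be fixed or strongly convergent, since data oscillating at wavelength $\sqrt\nu$ dissipate trivially. Deterministic $4/5$ laws [HPZZ, N] identify the energy flux with $\mathcal E_\nu$, but do not show that it is nonzero. See [Dr] for a survey.

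**Previous results.** Bruè and De Lellis [BD] proved anomalous dissipation on $\mathbb T^3$ with a viscosity-dependent force. Later forced examples have nearly Onsager-critical regularity [BCCDS, CP], total dissipation [C, CP], or time-independent forces [JS]; see also [L]. In all of them the force drives the mixing.

Without a force, Jeong and Yoneda [JY] obtained lower bounds on $\mathcal E_\nu$ that tend to zero with $\nu$. For passive scalars, anomalous dissipation is known for prescribed velocities [DEIJ, CCS, EL, AV], including weak Euler solutions built by convex integration [BSW]. To my knowledge, no unforced Navier–Stokes example with fixed or strongly convergent data was known.

**Theorem 1.** There is $s_0>0$ such that, for every $\varepsilon>0$, there is a nonzero divergence-free $u_0\in C^\infty(\Omega)\cap H^{s_0}(\Omega)$ with the following properties.

(i) For every $\nu>0$, (NS) has a unique Leray–Hopf solution $u^\nu$ with datum $u_0$. It is smooth for $t>0$ and satisfies the energy equality. There is a union of intervals $\mathcal V$, accumulating at $0$, such that
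$$\liminf_{\mathcal V\ni\nu\to0}\ \nu\int_0^1\|\nabla u^\nu\|_2^2\,dt\ \ge\ (1-\varepsilon)\,\tfrac12\|u_0\|_2^2 .$$

(ii) There are data $u_0^\nu\in\bigcap_kH^k$, converging to $u_0$ in $H^{s_0}$, whose global smooth solutions satisfy the same inequality as $\nu\to0$ without restriction.

Define the longitudinal structure function
$$S_3^\nu(t,r)=\frac1{4\pi}\int_\Omega\int_{\mathbb S^2}\big((u^\nu(t,x+ry)-u^\nu(t,x))\cdot y\big)^3\,dy\,dx .$$

**Corollary 2.** Consider either family in Theorem 1.

(a) If $r_\nu\to0$ and $r_\nu/\sqrt\nu\to\infty$, then, with an absolute constant $C$,
$$\limsup_{r_0\to0}\ \limsup_{\nu\to0}\ \sup_{r_\nu\le r\le r_0}\Big|\int_0^1\frac{S_3^\nu(t,r)}r\,dt+\frac45\mathcal E_\nu\Big|\le C\varepsilon\|u_0\|_2^2 .$$

(b) A subsequence converges in $C_w([0,1];L^2)$ to a weak solution $u$ of the unforced Euler equations with $u(0)=u_0$ and $\|u(1)\|_2^2\le\varepsilon\|u_0\|_2^2$.

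**Scope.** The proof uses the two unbounded directions of $\Omega$, and $u_0$ is unbounded near spatial infinity. I do not obtain the result on $\mathbb T^3$ or $\mathbb R^3$, Onsager-critical bounds, or statement (i) for all small $\nu$.

**Idea.** As in [JY, BD], we take $u=(v,\theta)$ independent of $x_3$. Then $v$ solves the planar Navier–Stokes equations and
$$\partial_t\theta+v\cdot\nabla\theta=\nu\Delta\theta .$$
A vortex dipole of size $d$ and speed $U$ has energy about $U^2d^2$. Its passage shears a strip of width $d$ by an amount of order one; this is Darwin's drift [Da]. Thus $1/d$ dipoles shear a unit area at energy cost $U^2d$, which can be small even when $U$ is large.

We put infinitely many dipoles into the initial datum, with small total energy. They cross the unit disc in stages that accumulate at time $1$. The stages act as alternating shears, the mechanism of [DEIJ, CCS, EL]. Sections 2 and 3 treat point vortices. Section 4 shows that viscous vortices stay concentrated, and Section 5 combines the two.

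**Notation.** We identify $\mathbb R^2$ with $\mathbb C$ and write
$$\langle x\rangle=1+|x|,\quad \nabla^\perp=(-\partial_2,\partial_1),\quad K=\tfrac1{2\pi}\nabla^\perp\log|x|,\quad \operatorname{Sh}(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix}.$$
A *propagator* along a trajectory is the derivative of the flow between two times.

## 2. One level of dipoles

We fix a large integer $A_0$ and then a much larger integer $A$. Let $N$ be a large even integer. Exponents $C$ in expressions $N^C$ are independent of $A_0$ and $A$. Implicit constants may depend on $A_0$ and $A$, but not on $N$. The notation $a\ll b$ means that $a/b\to0$ as $N\to\infty$. Set
$$R=N^{A_0},\quad \tau=N^{-A},\quad \alpha=\tau^4,\quad d=\tau^{1000},\quad n=N^{20}/d,\quad U=N^{-12}d^{-1/2},$$
$$\rho=U\tau/n=N^{-32}\tau d^{1/2},\quad \ell=\tau^2d^{1/2},\quad T=1-4N\tau,\quad T'=1-N\tau .$$

A *level* consists of $N$ *stages*. Stage $p$ occupies the interval $I_p=[T+3(p-1)\tau,\,T+3p\tau]$. Its direction is $1$ for odd $p$ and $i$ for even $p$. It has $n$ dipoles, indexed by $k=(3p-2)n+k'$ with $0\le k'<n$. Let $e_k$ be the direction of the stage containing $k$, and put
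$$h_k=-2+4k'/n,\qquad \varphi_k=\arctan(\alpha\{k\sqrt2\}),\qquad \sigma_k(t)=U(t-T)-\rho k,$$
where $\{\cdot\}$ is the fractional part. The *free motion* is
$$z_k^0=e_k(3+ih_k+\sigma_ke^{i\varphi_k}),\qquad q_k^0=e_ke^{i\varphi_k}.$$
On $[0,1]$ we have $-U\le\sigma_k\le4NU\tau$. Outside the interior of $I_p$ we have $|\sigma_k|\ge U\tau$.

Dipole $k$ consists of two vortices $\iota=(k,\pm)$, with positions $x_\iota=z_k\pm a_k$ and circulations $\gamma_\iota=\pm4\pi Ud$. Its self-induced velocity is $Uq_k$, where $q_k=-id/\bar a_k$. Note that $\sum|\gamma_\iota|\ll1/d$. Given offsets $\zeta_k\in[-\ell,\ell]$, the initial conditions are
$$z_k(0)=z_k^0(0)+ie_k\zeta_k,\qquad q_k(0)=q_k^0.\tag{1}$$

Earlier levels will create a background flow that we cannot compute accurately. We therefore allow a whole class of backgrounds. Put
$$\|b\|_*=\sup_{|x|\le1/d}\big(\langle x\rangle^2|b|+\langle x\rangle^3|\nabla b|\big).$$
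With $m_0=10^5A$, let $\mathcal B$ be the class of vector fields on $[0,1]\times\mathbb R^2$ satisfying
$$|\nabla^mb|\le N\langle x\rangle^{-2-m}\quad(0\le m\le m_0),\qquad \|b(t)-b(t')\|_*\le N|t-t'| .$$

**Proposition 3.** For large $N$ the offsets can be chosen so that the following holds for every $b\in\mathcal B$. Let $x_\iota$ be Lipschitz curves on $[0,t_*]\subset[0,1]$ that satisfy (1) and, almost everywhere,
$$\Big|\dot x_\iota-b(t,x_\iota)-\sum_{\iota'\ne\iota}\gamma_{\iota'}K(x_\iota-x_{\iota'})\Big|\le d^{10}.\tag{2}$$

(a) With $c_0>0$ independent of $N$,
$$|z_k-z_k^0|\le1,\qquad |q_k-q_k^0|\le\alpha,\qquad |z_k-z_l|\ge c_0\rho|k-l|.\tag{3}$$

(b) Suppose $t_*=1$. Let $v\in C([T,T'];C_b^2)$ be divergence free, and suppose that
$$\Big|\nabla^m\Big(v-b-\sum_\iota\gamma_\iota K(\cdot-x_\iota)\Big)\Big|\le d^{10}\qquad(m\le2)\tag{4}$$
at all points of $B_2$ at distance at least $d/10$ from the vortices. Let $\Phi$ be the flow map of $v$ over a stage with direction $e$.

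Then there is a set $\mathcal G\subset B_1$ with $|B_1\setminus\mathcal G|\lesssim N^{-5}$ such that, on the $d^{10}$-neighbourhood of $\mathcal G$ and in the frame $(e,ie)$,
$$|\Phi(x)-x|\lesssim N\tau,\qquad |\partial_2\Phi_1|\ge N^5/2,\qquad |\partial_1\Phi_1|,\,|\partial_1\Phi_2|,\,|\partial_2\Phi_2|\le2,\qquad |D^2\Phi|\le d^{-5}.$$

## 3. Proof of Proposition 3

### 3.1. A finite set of backgrounds

Cover $B_{1/d}$ by the unit disc and $O(\log N)$ dyadic annuli, and rescale each to unit size. Piecewise Taylor approximation shows that the time slices of fields in $\mathcal B$ have a $d$-net for $\|\cdot\|_*$ of log-cardinality
$$\lesssim(N/d)^{2/(m_0-1)}\log^2N\ll N.$$
Sampling at times spaced by $d/\sqrt\tau$ gives a finite set $\mathcal N\subset\mathcal B$ such that
$$\log\#\mathcal N\le2N\sqrt\tau/d,\qquad \min_{\tilde b\in\mathcal N}\sup_t\|b-\tilde b\|_*\lesssim Nd/\sqrt\tau\quad(b\in\mathcal B).\tag{5}$$
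Below, $\tilde b\in\mathcal N$ is such an approximation of $b$.

### 3.2. Motion of the dipoles

This subsection applies to arbitrary offsets. Use the time $s=Ut$ and write $Z=(z_k,q_k)_k$. Take sums and differences in (2), and use $q'=-q\,\overline{a'/a}$. While $|q_k|\asymp1$ and $r_{kl}:=|z_k-z_l|\gg d$, we obtain
$$(z_k,q_k)'=(q_k,0)+F_k^b(Z)+F_k^{\rm int}(Z)+O(d^9),\qquad F_k^{\rm int}=\sum_{l\ne k}F_{kl}.$$
The $z$ and $q$ components of these terms satisfy
$$F_k^b=\frac NU\big(O(\langle z_k\rangle^{-2}),\,O(\langle z_k\rangle^{-3})\big),\qquad F_{kl}=d^2\big(O(r_{kl}^{-2}),\,O(r_{kl}^{-3})\big).\tag{6}$$
First derivatives in $q$ obey the same bounds. First derivatives in $z$ gain a factor $\langle z_k\rangle^{-1}$ or $r_{kl}^{-1}$, respectively. Moreover, $F^b$ is linear in $b$, and for $|z_k|\le2U$ its bound in (6) holds with $\|b\|_*$ in place of $N$.

Let $\sigma^\pm$ denote positive and negative parts. Define
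$$w_k=1+\sigma_k^+,\qquad \|Z\|=\max_k\sup_s\Big(\frac{|z_k|}{w_k}+|q_k|\Big),$$
$$(\mathcal DF)_k(s)=\int_0^s\big(F_k^z+(s-s')F_k^q,\ F_k^q\big)\,ds'.$$
Since $s-s'\le w_k(s)(1+\sigma_k^-(s'))$,
$$\|\mathcal DF\|\lesssim\max_k\int\big(|F_k^z|+(1+\sigma_k^-)|F_k^q|\big)\,ds.\tag{7}$$
Paths at distance $o(1)$ from $Z^0$ satisfy $\langle z_k\rangle\asymp\langle\sigma_k\rangle$. For such paths, (6) and (7) give
$$\|\mathcal DF^b(Z)\|\lesssim U^{-1}\sup_t\|b\|_*,\qquad \|\mathcal DF^b(Z)-\mathcal DF^b(\hat Z)\|\lesssim\frac NU\|Z-\hat Z\|.\tag{8}$$

Define two approximate motions, both independent of the offsets:
$$Z^1=Z^0+\mathcal DF^{\tilde b}(Z^0),\qquad Z^2=Z^0+\mathcal D(F^{\tilde b}+F^{\rm int})(Z^1).$$
Write $\boldsymbol\zeta=(ie_k\zeta_k,0)_k$. Let $\mathcal U$ be the convex set of paths satisfying $\|Z-Z^1-\boldsymbol\zeta\|\le d^{3/4}$ for some choice of offsets.

**Separation in $\mathcal U$.** The free motion satisfies
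$$|z_k^0-z_l^0|\gtrsim\rho|k-l|+|\sigma_k||\varphi_k-\varphi_l|.\tag{9}$$
If $e_k=e_l$, this follows from $|\sigma_k-\sigma_l|=\rho|k-l|$ and $|h_k-h_l|\lesssim\rho|k-l|/(U\tau)$. Otherwise $|\sigma_k|+|\sigma_l|\ge\rho|k-l|\ge U\tau$, and the distance is comparable to $|\sigma_k|+|\sigma_l|$.

Since $\sqrt2$ is badly approximable, $|\varphi_k-\varphi_l|\gtrsim\alpha/|k-l|$. The right side of (9) is therefore at least a constant times
$$r_k:=(\alpha\rho\lambda_k)^{1/2},\qquad\text{where }\lambda_k=\rho+|\sigma_k|.$$

Put $M_k=z_k^1-z_k^0$. By (6)–(8), $|M_k|\lesssim Nw_k/U\lesssim N^2\tau$ and $|M_k'|\lesssim N/U$. If $\rho|k-l|\le1$, then $k$ and $l$ belong to the same stage. Subtracting the integrals that define $M_k$ and $M_l$ gives
$$|M_k-M_l|\lesssim\frac NU\,w_k\big(\rho|k-l|+|\varphi_k-\varphi_l|\big).\tag{10}$$
Because $N\alpha/U\ll\rho$, the difference $M_k-M_l$ is negligible compared with (9), whether or not $\rho|k-l|\le1$. We also have $\ell+d^{3/4}w_k\ll\rho+r_k$. Hence every path in $\mathcal U$ satisfies
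$$r_{kl}\gtrsim\rho|k-l|+r_k.\tag{11}$$

**Interactions in $\mathcal U$.** The centres with $\rho|k-l|\le\lambda_k/2$ are mutually separated by $cr_k$. We sum over them by planar packing, and over the other centres using $r_{kl}\gtrsim\rho|k-l|$. This gives
$$\sum_{l\ne k}r_{kl}^{-m}\lesssim Nr_k^{-m}\qquad(m=2,3,4).$$
Since $\alpha\rho\ge d^{0.51}$ and $U\le d^{-1/2}$, integration yields
$$Nd^2\int\big(r_k^{-2}+\langle\sigma_k\rangle r_k^{-3}\big)\,ds+Nd^2\int_{\sigma_k\le-1}\langle\sigma_k\rangle r_k^{-4}\,ds\ \lesssim\ N^2d^{0.98}\ \ll\ d^{0.9}.\tag{12}$$
Thus $\|\mathcal DF^{\rm int}\|\lesssim d^{0.9}$ on $\mathcal U$.

**Proof of (a).** The true motion satisfies
$$Z=Z^0+\boldsymbol\zeta+\mathcal D(F^b+F^{\rm int})(Z)+O(d^8).$$
As long as $\|Z-Z^1-\boldsymbol\zeta\|\le d^{3/4}$, estimates (5), (8) and (12) give
$$\|Z-Z^1-\boldsymbol\zeta\|\lesssim\frac{Nd}{U\sqrt\tau}+\frac NU\Big(\frac NU+\ell\Big)+d^{0.9}\lesssim d^{0.9}.$$
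By continuity this holds up to $t_*$, and (3) follows.

The same estimates give $\|Z^2-Z^1\|\lesssim d^{0.9}$ and
$$\dot z_k,\ \dot z_k^2=Ue_k(1+O(\alpha)),\qquad a_k=ide_k(1+O(\alpha)),\qquad |\dot a_k|\lesssim Ud^{4/3}.\tag{13}$$

**Dependence on the offsets.** We claim that
$$|z_k-z_k^2-ie_k\zeta_k|\le\tau d\qquad\text{while }\sigma_k\le-1.\tag{14}$$
Subtract the integral equations for $Z$ and $Z^2$, and use $\|Z-Z^1\|\le2\ell$. By (8), the background terms contribute $O(N\ell/U+Nd/(U\sqrt\tau))\ll\tau d$.

While $\sigma_k\le-1$, we have $w_k=1$ and $w_l\lesssim1+r_{kl}$. The two components of $F_{kl}(Z)-F_{kl}(Z^1)$ are then bounded by
$$C\ell d^2(r_{kl}^{-2}+r_{kl}^{-3})\quad\text{and}\quad C\ell d^2(r_{kl}^{-3}+r_{kl}^{-4}).$$
By (12), they contribute $O(\ell d^{0.9})\ll\tau d$. This proves (14).

### 3.3. A single ideal encounter

In the frame of a dipole with vortices at $\pm i$ and unit speed, the velocity is $V=\nabla^\perp H_0$, where
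$$H_0(\xi)=\operatorname{Im}\xi+2\log\frac{|\xi-i|}{|\xi+i|},\qquad \overline{V(\xi)}=\frac{3-\xi^2}{1+\xi^2}.$$
This is the classical flow past Kelvin's oval. Its only stagnation points are the nondegenerate saddles $\pm\sqrt3$, which lie on $H_0=0$. For each $y\ne0$ there is one unbounded orbit $\Gamma_y$ on which $H_0=y$. Put $L_y=2+1/|y|$.

**Lemma 4.** The orbit $\Gamma_y$ stays at distance at least $1/2$ from $\pm i$. The time integral of $\langle\xi\rangle^{-2}$ along it is $O(\langle y\rangle^{-1}\log L_y)$, and its propagators are bounded by $L_y^C$.

There is a smooth unbounded function $f$ on $\mathbb R\setminus\{0\}$, with $\langle y\rangle|f|+|f'|\le L_y^C$, such that the propagator along $\Gamma_y$ from $\operatorname{Re}\xi\ge R/2$ to $\operatorname{Re}\xi\le-R/2$ is
$$\operatorname{Sh}(f(y))+O(L_y^CR^{-2}).$$

*Proof.* By symmetry take $y>0$. Then $\Gamma_y\subset\{\operatorname{Im}\xi>y\}$, while $H_0<0$ on $B(i,1/2)$. This gives the distance bound.

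At infinity, $V=-1+O(|\xi|^{-2})$. The orbit spends time $O(\log L_y)$ near the saddles, and bounded time in the rest of $B_{10}$. This proves the integral bound. Since $|\nabla V|\lesssim\langle\xi\rangle^{-3}$ on the orbit, Gronwall's inequality bounds the propagators.

Use the frame $(-V,-V^\perp/|V|^2)$. It has determinant one and equals $\mathrm{Id}+O(|\xi|^{-2})$ at infinity. The flow transports $V$ and preserves area. In this frame its propagator is therefore $\operatorname{Sh}(\int g(\xi(t))\,dt)$, where $g$ is smooth and
$$|g|\lesssim\langle\xi\rangle^{-3}|V|^{-2},\qquad |\nabla g|\lesssim\langle\xi\rangle^{-4}|V|^{-3}.$$
Let $f(y)$ be the integral of $g$ over the whole orbit. On $\Gamma_y$ we have $|V|\gtrsim\min(1,y^{1/2})$. This gives the bound on $f$ and the formula for the propagator. To bound $f'$, start the orbits on $\operatorname{Re}\xi=10$ and differentiate under the integral, using the propagator bound.

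Finally, the transit time from $\operatorname{Re}\xi=10$ to $\operatorname{Re}\xi=-10$ tends to infinity as $y\downarrow0$. Its derivative in $y$ is bounded by a constant times the corresponding propagator, hence by $C(1+|f(y)|)$. So $f$ is unbounded. ∎

### 3.4. Choice of the offsets

Fix $\tilde b\in\mathcal N$ and a stage, and rotate so that its direction is $1$. In this subsection and the next, $k$ ranges over this stage.

For $x\in B_1$, let $Y(t)$ be the trajectory of $\tilde b$ that starts from $x$ at the beginning of the stage. Then $|Y-x|+|D_xY-\mathrm{Id}|\lesssim N\tau$. By (13), there is a unique time $t_k(x)$ at which $\operatorname{Re}z_k^2=\operatorname{Re}Y$. At that time $-5\le\sigma_k\le-3/2$. Define
$$\eta_k(x)=\operatorname{Im}(Y-z_k^2)(t_k),\qquad y_k=\frac{\eta_k-\zeta_k}d,\qquad S(x)=\sum_{0<|y_k|\le R}f(y_k).$$
The functions $\eta_k$ do not depend on the offsets. Implicit differentiation gives $\partial_{x_2}\eta_k=1+o(1)$. Hence
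$$|\{x\in B_1:|y_k|\le a\}|\lesssim ad\qquad(a>0).\tag{15}$$

**Many dipoles are aimed near each particle.** We claim that for every $x\in B_1$,
$$\#\{k:|\eta_k(x)|\le\ell/2\}\gtrsim n\ell.\tag{16}$$
The formula for the free motion gives
$$\eta_k=c_k+\hat c_k\,\alpha\{k\sqrt2\}+o(\ell),$$
where
$$c_k=\operatorname{Im}(Y-M_k)(t_k)-h_k,\qquad \hat c_k=3-\operatorname{Re}Y(t_k)\in[3/2,5].$$

Divide the stage into blocks of $L=N\tau^2d^{-1/2}$ consecutive indices. If $|k-l|\le L$, then $U|t_k-t_l|\lesssim\rho L+\alpha^2\lesssim\tau^3$. By (10) and the bounds on $\dot Y$ and $M_k'$, the quantities $Y(t_k)$ and $M_k(t_k)$ change by $O(N\tau^3/U)\ll L/n$. So $c_k$ and $\hat c_k$ change by at most $5L/n=5N^{-19}\ell$.

During the stage, $c_k$ passes from above $1/2$ to below $-1/2$. There are therefore $\gtrsim\alpha n/L$ blocks on which $-\alpha\le c_k\le-\alpha/2$. Any $L$ consecutive multiples of $\sqrt2$ are $C/L$-dense modulo one, and $\ell/\alpha=N/L$. Each of these blocks thus contains $\gtrsim L\ell/\alpha$ indices with $|\eta_k|\le\ell/2$. This proves (16).

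**Random offsets.** We use two classical inequalities for independent random variables.

* *Kolmogorov–Rogozin* [R]. If $\mathcal Q(X)=\sup_a\mathbb P(a\le X\le a+1)$, then $\mathcal Q(\sum X_k)\le C\big(\sum(1-\mathcal Q(X_k))\big)^{-1/2}$.
* *McDiarmid* [McD]. If a function of $n$ variables changes by at most $c$ when one variable is changed, it exceeds its mean by $a$ with probability at most $\exp(-2a^2/(nc^2))$.

Choose the $\zeta_k$ independently and uniformly in $[-\ell,\ell]$. For each index counted in (16), the corresponding term of $S(x)$ vanishes with probability at least $1/2$. By Lemma 4, it has modulus at least $2$ with probability $\gtrsim d/\ell$. Hence
$$\mathbb P(|S(x)|<N^5)\lesssim N^5(nd)^{-1/2}=N^{-5}.$$
By (15), changing one offset changes the area of $\{x\in B_1:|S|<N^5\}$ by $O(Rd)$. This area is therefore $O(N^{-5})$, except with probability at most $\exp(-cN^{-30}R^{-2}/d)$.

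If $A$ is large relative to $A_0$, (5) permits a union bound over all $\tilde b\in\mathcal N$ and all stages. **We fix offsets for which the area bound holds in every case.**

Let $\mathcal G$ be the set of $x\in B_1$ such that
$$|S|\ge N^5,\qquad \min_k|y_k|\ge N^{-25},\qquad \sum_k\langle y_k\rangle^{-1}\le N^{26}.\tag{17}$$
By (15), the second condition fails on area $O(N^{-5})$, and the last sum has integral $O(N^{20}\log N)$. Thus $|B_1\setminus\mathcal G|\lesssim N^{-5}$.

### 3.5. The true particle motion

Let $X(t)$ be the trajectory of $v$ from $x\in\mathcal G$. Put $\xi_k=(X-z_k)/d$ and $\kappa_k=U(t-t_k)/d$. By (13) and (14),
$$(Y-z_k)/d=iy_k-\kappa_k+O(\tau+\alpha|\kappa_k|).\tag{18}$$
We track the transverse position of $X$ using the stream function in the moving frame:
$$H(t,x)=x_2+\psi/U,\qquad \psi=2Ud\sum_k\log\frac{|x-z_k-a_k|}{|x-z_k+a_k|}.$$
Assume, on an initial part of the stage, that $X$ stays at distance at least $d/4$ from the vortices and that
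$$|X-Y|\le N^{28}d,\qquad |H(t,X)-\operatorname{Im}Y|\le\tau^{1/3}d.\tag{19}$$
Initially $X=Y$ and $|\psi|/U\lesssim nd^2/(U\tau)\ll\tau d$. We improve all three assumptions, taking $A_0>28$.

**Encounters.** Let $\mathcal I_k=\{t:|\kappa_k|\le R\}$ if $|y_k|\le R$, and let $\mathcal I_k$ be empty otherwise. These intervals are disjoint, by (3), (18) and $Rd\ll\rho$. Outside $\mathcal I_k$,
$$|\xi_k|\asymp|y_k|+|\kappa_k|\ge R.\tag{20}$$

On $\mathcal I_k$, the vector field governing $d\xi_k/d\kappa_k$ is $V+O(\alpha)$ in $C^1$, away from the discs $B(\pm i,1/5)$. This follows from (4) and (13). The background contributes $O(N/U)$ and the other dipoles contribute $O(d^2/\rho^2)$.

At the start of $\mathcal I_k$, (18) and (19) give
$$\xi_k=R+iy_k+O(N^{28}),\qquad H_0(\xi_k)=y_k+O(\tau^{1/3}).$$
Here we used that the other dipoles contribute $O(Nd/\rho)$ to $H/d$. The ideal orbit through this point has $|H_0|\ge N^{-25}/2$. By Lemma 4, its propagators are at most $N^C$, and in time $2R$ it moves by $-2R+O(\log N)$.

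By Duhamel's formula, the true orbit and its propagators differ from the ideal ones by $O(\alpha R^2N^C)$. In particular, $X$ stays at distance at least $d/3$ from the vortices, and the propagator over $\mathcal I_k$ is
$$\operatorname{Sh}(f(y_k))+O(N^CR^{-2}).\tag{21}$$
Lemma 4, (17) and (20) also give
$$U\int\sum_k\langle\xi_k\rangle^{-2}\,dt\lesssim d\log N\sum_k\langle y_k\rangle^{-1}\lesssim N^{27}d.\tag{22}$$

**Improvement of (19).** Put $\hat b=v-\nabla^\perp\psi$. Dipoles of other stages are at distance $\gtrsim U\tau$ and contribute $o(d)$ in $C^1$. So along $X$,
$$|\hat b-\tilde b|\lesssim Nd/\sqrt\tau,\qquad |\hat b|+|\nabla\hat b|\lesssim N,\qquad |\nabla\psi|\lesssim U\sum_k\langle\xi_k\rangle^{-2}.$$
Gronwall's inequality and (22) give $|X-Y|\lesssim N^{27}d$.

Next, since $v=(U,0)+U\nabla^\perp H+\hat b$,
$$(\partial_t+v\cdot\nabla)H=\operatorname{Im}\hat b+U^{-1}(\partial_t+U\partial_1+\hat b\cdot\nabla)\psi.$$
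By (13), the last term is bounded by a constant times
$$U\sum_k\big(\alpha\langle\xi_k\rangle^{-2}+d^{4/3}\langle\xi_k\rangle^{-1}\big)\lesssim\alpha U\sum_k\langle\xi_k\rangle^{-2}+\frac{nUd^{8/3}}\alpha .$$
The final fraction is at most $d$. Integrating, we find
$$|H(t,X)-\operatorname{Im}Y|\lesssim(\alpha N^{27}+N\sqrt\tau+N^{29}\tau)\,d\ll\tau^{1/3}d.$$
The assumptions therefore hold throughout the stage.

**The derivative of the flow.** By (17) and (20), the integral of $|\nabla v(t,X)|$ outside the encounters is
$$\lesssim N\tau+\sum_k(R+|y_k|)^{-2}\lesssim N^{26}/R.$$
There are $O(N^{26}R)$ encounters. By (21), $D\Phi(x)$ is thus a product of shears $\operatorname{Sh}(f(y_k))$ and identity matrices, with perturbations whose norms sum to $O(N^C/R)$. Every partial product of the unperturbed factors has norm at most $1+\sum|f(y_k)|\le N^C$. Expanding the product and choosing $A_0$ large gives
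$$D\Phi(x)=\operatorname{Sh}(S(x))+o(1).$$
All intermediate propagators are likewise bounded by $N^C$.

Finally, $|\nabla^2v|\lesssim d^{-4}$ within distance $d/10$ of the trajectory. By Duhamel's formula, trajectories starting within $d^{10}$ of $x$ stay within $N^Cd^{10}$ of $X$. Their propagators differ from those along $X$ by at most $N^Cd^6$, and $|D^2\Phi|\le N^Cd^{-4}$. Together with (17), this proves (b). ∎

## 4. Confinement of a viscous vortex

We need confinement under a strain of size $P$ for a core whose radius is a power of $1/P$. We use the logarithmic energy, as Meyer [Me] does for Euler vortices, together with the symmetrized cutoff argument of Marchioro and Pulvirenti [MP].

For a probability density $\omega\le1/(\pi\delta^2)$ with finite second moment, define
$$E(\omega)=\iint\log\frac\delta{|x-y|}\,\omega(x)\omega(y)\,dx\,dy,\qquad \mathsf D(\omega)=\tfrac14-E(\omega).$$

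**Lemma 5.** We have $\mathsf D\ge0$. If $\mathsf D\le1$, the mass outside some disc of radius $C\delta$ is at most $\mathsf D$.

*Proof.* Scale to $\delta=1$. By rearrangement, a density of mass $m$ bounded by $1/\pi$ has energy at most that of a disc, namely $m^2(\frac14-\frac12\log m)$. This gives $\mathsf D\ge0$.

The integral $\int\log^+(1/|x-y|)\,\omega(y)\,dy$ is bounded uniformly in $x$. Since $E\ge-1$, some point $x_0$ satisfies $\int\log^+|x_0-y|\,\omega(y)\,dy\le C$. So half of the mass lies in $B(x_0,C_1)$, for an absolute constant $C_1$.

Let $\omega''$ be the part of $\omega$ outside $B(x_0,C_2)$, let $\mu$ be its mass, and put $\omega'=\omega-\omega''$. Then
$$E(\omega)=E(\omega')+\iint\log\frac1{|x-y|}\,\omega''(x)(2\omega'+\omega'')(y)\le\tfrac14+\mu\big(C-\log(C_2-C_1)\big).$$
For large $C_2$, this gives $\mu\le\mathsf D$. ∎

By mollifying a disc, fix a smooth radial probability density $\omega_\delta\le1/(\pi\delta^2)$, supported in $B_{2\delta}$, with $\mathsf D(\omega_\delta)\le\delta^2$.

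**Lemma 6.** Let $P$ be large, $r_*=P^{-10}$, $\delta=P^{-100}$, $\nu\le\delta^{10}$ and $P^{-1}\le|\gamma|\le1$. Let $v$ be divergence free with $|v|\le1/\nu$. Let $\omega$ solve
$$\partial_t\omega+v\cdot\nabla\omega=\nu\Delta\omega$$
on $[0,t_*]\subset[0,1]$, starting from a translate of $\omega_\delta$, and let $x(t)$ be its centroid. Assume that, at all times:

1. The mass outside $B(x(t),r_*)$ is at most $\nu^{100}$.
2. On this disc, $|v-\gamma K*\omega-\nabla^\perp\Psi|\le\delta^{10}$, where $|\nabla^m\Psi|\le P$ for $1\le m\le3$ and $|\partial_t\nabla^2\Psi|\le P$ on $\mathbb R^2$.

Then, for every $M$, the mass outside $B(x(t),r_*)$ is at most $C_M\nu^M$, where $C_M$ depends only on $M$.

*Proof.* We use the maximum principle and the bound $\|K*g\|_\infty\lesssim\|g\|_1^{1/2}\|g\|_\infty^{1/2}$. Put $y=x-x(t)$ and $m_2=\sup_t\int|y|^2\omega$.

The drift bound gives $\int|y|^4\omega\lesssim\nu^{-4}$. By Cauchy–Schwarz, $\int_{|y|>r_*}\langle y\rangle^2\omega\lesssim\nu^{48}$. Hence $m_2\le2r_*^2$, and the exterior of the disc is negligible in Step 1.

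**Step 1: the second moment.** Set
$$Q(t,y)=\Psi(t,x(t)+y)-\Psi(t,x(t))-\nabla\Psi(t,x(t))\cdot y.$$
Since $\int(K*\omega)\omega=0$ and $\int y\,\omega=0$, we have $\dot x=\nabla^\perp\Psi(t,x(t))+O(Pm_2+\delta^{10})$. In the moving frame the velocity is therefore
$$\gamma K*\omega+\nabla^\perp Q+c(t)+\mathsf e,$$
where $|c|\lesssim Pm_2+\delta^{10}$, $|\mathsf e|\le\delta^{10}$ on $B_{r_*}$, and $|\mathsf e|\lesssim1/\nu$ everywhere. Taylor's formula gives
$$|Q|+|\partial_tQ|\lesssim P^2|y|^2,\qquad |\nabla Q|\lesssim P|y|.$$

Let $\psi=\frac1{2\pi}\log|\cdot|*\omega$. Then
$$\frac d{dt}\Big(\frac{\gamma\mathsf D}{4\pi}+\int Q\omega\Big)=\int\omega\big[(c+\mathsf e)\cdot\nabla(\gamma\psi+Q)+\nu(\gamma\omega+\Delta Q)+\partial_tQ\big].$$
Since $\int\omega\nabla\psi=0$, the right side is $O(P^2m_2+\delta^7)$. Consequently $\mathsf D\lesssim\delta^2+P^3m_2$, which is small.

The disc in Lemma 5 must then meet $B_{r_*}$. As the centroid minimizes the second moment,
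$$m_2\lesssim\delta^2+r_*^2(\delta^2+P^3m_2).$$
Absorbing the last term gives $m_2\lesssim\delta^2$.

**Step 2: a first bound on the outer mass.** On the annulus $e^{-10}r_*\le|y|\le r_*$, define
$$\Lambda=\log(|y|/r_*)+10-t+2\pi Q/\gamma .$$
The last term and its time derivative are $O(P^{-17})$. The gradient of $\Lambda$ is $O(1/r_*)$ and is orthogonal to $\gamma K+\nabla^\perp Q$. Hence
$$(\partial_t+W\cdot\nabla)\Lambda\le0\quad\text{whenever}\quad|W-\gamma K-\nabla^\perp Q|\le r_*/P.\tag{23}$$

Let $\phi=g(\Lambda)$, where $g$ increases smoothly from $0$ to $1$ on $[2,3]$. Extend $\phi$ by $0$ inside the annulus and by $1$ outside it. Split $\omega=\omega'+\omega''$ at radius $e^{-10}r_*$. The outer part $\omega''$ has mass $\mu\lesssim\delta^2/r_*^2$.

On the support of $\nabla\phi$ we have $|K*\omega'-K|\lesssim\delta/r_*^2$. So (23) applies to the velocity with $\gamma K*\omega''$ removed. Symmetrizing the removed term gives
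$$\frac d{dt}\int\phi\omega\le\frac\gamma2\iint(\nabla\phi(y)-\nabla\phi(y'))\cdot K(y-y')\,\omega''(y)\omega''(y')+\frac{C\nu}{r_*^2}\le\frac{C(\mu^2+\nu)}{r_*^2}\le\delta^3 .$$
Initially $\int\phi\omega=0$. Thus the mass outside radius $e^{-5}r_*$ is at most $\delta^3$.

**Step 3: iteration.** For $|y|\ge e^{-4}r_*$ we now have $|K*\omega-K|\lesssim\delta/r_*^2+\delta^{1/2}$. So (23) applies to the full velocity where $7\le\Lambda\le8$.

Put $g_0=1$. For $1\le j\le2M$, let $g_j$ increase from $0$ to $1$ on $[7+\frac{j-1}{2M},\,7+\frac j{2M}]$. Then
$$\frac d{dt}\int g_j(\Lambda)\,\omega\le C_M\nu r_*^{-2}\int g_{j-1}(\Lambda)\,\omega .$$
Since $\nu r_*^{-2}\le\nu^{1/2}$, iteration proves the lemma. ∎

## 5. Proof of Theorem 1

### 5.1. The initial datum

Take $N_1$ large and even, and set $N_{j+1}=2\lceil\exp\sqrt{N_j}\,\rceil$. Level $j$ is the configuration of Proposition 3 with $N=N_j$, rotated through the angle $\vartheta_j=\sum_{l<j}1/N_l$. Its parameters carry the subscript $j$. Note that $T_j'<T_{j+1}$. Put $P_j=d_j^{-10}$, $\delta_j=P_j^{-100}$, and
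$$v^{(j)}=\sum_{\iota\text{ in level }j}\gamma_\iota K*\omega_{\delta_j}(\cdot-x_\iota(0)).$$

Each level has zero total circulation, so its energy is given by the logarithmic interaction of its vorticity. Each dipole contributes $O(U^2d^2\log N)$, and each pair of dipoles contributes $O(U^2d^4/r_{kl}^2)$. By (3), the total is $O(NnU^2d^2\log N)=O(N^{-3}\log N)$. Hence
$$\|v^{(j)}\|_2\le N_j^{-1},\qquad \|\nabla v^{(j)}\|_2\le\delta_j^{-2}.$$
By interpolation, $v_0=\sum_jv^{(j)}$ converges in $H^{s_0}$ for some $s_0=s_0(A)\in(0,1)$. Its vorticity is a locally finite sum of smooth functions, so $v_0$ is smooth. Write $v_0^J=\sum_{j\le J}v^{(j)}$.

Fix a nonzero $\chi_0\in C_c^\infty(B_{1/2})$ with $0\le\chi_0\le1$. Set
$$\Theta_0=\tfrac12d_1^{20}\chi_0(x)\sin(x_1/d_1^{20}),\qquad \theta_0=\partial_1\Theta_0,\qquad u_0=(v_0,\theta_0).$$
Then $\|\nabla\Theta_0\|_\infty\le1$ and $\|\theta_0\|_2\asymp1$, uniformly for large $N_1$.

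We write $O(\nu^\infty)$ for a quantity that is $O(\nu^M)$ for every $M$.

**Proposition 7.** Let $J\to\infty$ and $\nu\to0$ along a sequence satisfying
$$(\log N_J)^2\le\log(1/\nu)\le2N_J.\tag{24}$$
Let $(v,\theta)$ solve (NS), independently of $x_3$, with $\theta(0)=\theta_0$ and $\|v(0)-v_0^J\|_2=O(\nu^\infty)$. Then
$$\limsup\|\theta(1)\|_2\lesssim1/N_1.$$

We prove this in §§5.2–5.4. By (24), $\delta_J^{-1}=\nu^{-o(1)}$ and $N_J^{-N_J}=O(\nu^\infty)$.

### 5.2. Removing the perturbation of the datum

Put $t_0=\nu^3$. The energy and enstrophy inequalities give $\|\operatorname{curl}v\|_2\lesssim(\nu t)^{-1/2}$. Nash's estimate then gives $\|\operatorname{curl}v\|_\infty\lesssim(\nu t)^{-1}$, and hence $\|v\|_\infty\lesssim(\nu t)^{-1/2}$. Parabolic energy estimates on intervals of length $\nu^5$ now yield
$$\|v(t)\|_{H^m}+\|\theta(t)\|_{H^m}\lesssim_m\nu^{-C_m}\qquad(t_0\le t\le1).\tag{25}$$

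Let $v^J$ be the solution with datum $v_0^J$. It also satisfies (25). The $L^1$ and $L^\infty$ bounds on its vorticity give $\|v^J\|_\infty\le\delta_J^{-2}\le1/\nu$. So $\|v-v^J\|_2$ grows at exponential rate at most $\nu^{-3}$, and is $O(\nu^\infty)$ at time $t_0$. By (25), the same is true in every $H^m$.

Set $\hat v=v^J$ on $[0,t_0)$ and $\hat v=v$ afterwards. For each vortex $\iota$ of level $j\le J$, let $\omega_\iota$ solve the advection–diffusion equation with drift $\hat v$ and datum $\omega_{\delta_j}(\cdot-x_\iota(0))$. Write
$$\hat v=\sum_\iota\gamma_\iota K*\omega_\iota+v^{\rm rem}.$$
The remainder vanishes before $t_0$. Afterwards its curl solves the same advection–diffusion equation, so $\|\nabla v^{\rm rem}\|_4=O(\nu^\infty)$. Also $\|v^{\rm rem}\|_4\le\nu^{-C}$. The Gagliardo–Nirenberg inequality gives
$$\|v^{\rm rem}\|_\infty=O(\nu^\infty),\qquad \|\hat v\|_\infty\le1/\nu.$$

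### 5.3. The vortices follow the prescribed motion

Let $x_\iota(t)$ be the centroid of $\omega_\iota$. For $\iota$ in level $j$, call $\mathcal C_\iota=B(x_\iota,d_j^{100})$ its *core*. Let $[0,t_*]$ be the maximal subinterval of $[0,1]$ on which:

* **(B1)** Each $\omega_\iota$ has mass at most $\nu^{100}$ outside its core.
* **(B2)** Each level satisfies (3), with every inequality weakened by a factor $2$.

We improve both conditions.

**Different levels stay apart.** Level $j$ lies in $B_{2U_j}$. For $t\notin(T_j,T_j')$ it lies outside $B_{U_j\tau_j/2}$. Let $l<j$. If $t\le T_j$, these facts separate levels $l$ and $j$.

If $t\ge T_j$, the vortices of level $l$ have arguments within $O(\alpha_l)$ of $\vartheta_l+\frac\pi2\mathbb Z$. Their distance from the two axes of level $j$ is thus $\gtrsim U_l\tau_l/N_l$. Any vortex of level $j$ in $B_{3U_l}$ is within distance $5$ of those axes. So vortices of different levels are always at distance at least $2$.

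**The velocity of the cores.** By (B1),
$$\hat v=\sum_\iota\gamma_\iota K*(\mathbf 1_{\mathcal C_\iota}\omega_\iota)+O(\nu^{40}).\tag{26}$$
Replacing cores of level $j$ by point vortices causes an error $O(d_j^{90})$ in $C^2$, at distance at least $d_j/20$ from their centres.

At distance at least $1$ from level $j$, the field of its cores has $C^2$ size
$$\lesssim d_j^{90}+U_jd_j^2\sum_{k\ge0}(1+\rho_jk)^{-2}\ll d_j^{1/2},\tag{27}$$
by (B2). In particular, all later levels together contribute $O(d_{j+1}^{1/2})\ll\delta_j^{10}$ on a core of level $j$.

**Improvement of (B1).** Let $G_r$ be a smooth function equal to $\frac1{2\pi}\log|x|$ for $|x|\ge r/2$, with $|\nabla^mG_r|\lesssim_m(r+|x|)^{-m}$ for $m\ge1$. For $\iota$ in level $j$, set
$$\Psi_\iota=\sum_{\iota'\ne\iota,\ \text{level}\le j}\gamma_{\iota'}G_{d_j}*\omega_{\iota'},\qquad F_\iota=\hat v-\gamma_\iota K*\omega_\iota.$$
By (26) and (27), $|F_\iota-\nabla^\perp\Psi_\iota|\le\delta_j^{10}$ on $\mathcal C_\iota$. Also $|\nabla^m\Psi_\iota|\lesssim d_j^{-1-m}$, so $|F_\iota|\lesssim d_j^{-2}$ on $\mathcal C_\iota$.

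For a test function $\phi$ and a vortex $\iota'$ of level at most $j$, symmetrizing the self-interaction gives
$$\Big|\frac d{dt}\int\phi\,\omega_{\iota'}\Big|\lesssim d_j^{-2}\|\nabla\phi\|_\infty+\|\nabla^2\phi\|_\infty .$$
Hence $|\partial_t\nabla^2\Psi_\iota|\lesssim d_j^{-6}$. Lemma 6 applies with $P=P_j$, and the mass outside each core is $O(\nu^\infty)$, uniformly in $\iota$. The error in (26) is therefore also $O(\nu^\infty)$.

**Improvement of (B2).** Define $b_1=0$ and
$$b_j=\sum_{\text{level}<j}\gamma_\iota\nabla^\perp G_1*\omega_\iota .$$
Using zero total circulation for $b_j$, and the equation for $\omega_\iota$ for $\partial_tb_j$, we get
$$|\nabla^mb_j|+|\nabla^m\partial_tb_j|\lesssim\langle x\rangle^{-2-m}\sum_{\text{level}<j}|\gamma_\iota|\int(1+|\hat v|)\langle y\rangle^{m+3}\omega_\iota\,dy\qquad(m\le m_0).$$
On the cores, $\langle y\rangle+|\hat v|\le\delta_{j-1}^{-2}$. Outside them the integrals are $O(\nu^\infty)$, by Cauchy–Schwarz, since each moment of $\omega_\iota$ is bounded by a power of $1/\nu$. The sum is thus bounded by a fixed power of $N_{j-1}$, which is much less than $N_j$. So $b_j$, extended constantly after $t_*$, belongs to the class $\mathcal B$ of level $j$.

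On $\mathcal C_\iota$, the field $F_\iota$ equals $b_j$ plus the point-vortex field of the other vortices of level $j$, up to $O(d_j^{90})$. That sum has gradient $O(d_j^{-3})$ there. Since $\dot x_\iota=\int F_\iota\omega_\iota$, inequality (2) holds. Proposition 3(a) improves (B2). By continuity, $t_*=1$.

**The velocity near the origin.** Let $t\ge t_0$. Interpolation with (25) shows that the error in (26) is $O(\nu^\infty)$ in $C^2$ at distance at least $d_j/20$ from the vortices of each level $j$.

For a continuous path $\beta$ with $|\beta|\le\nu^{1/4}$, put $v_\beta(t,x)=v(t,x+\beta(t))$. Since $\nu^{1/4}$ is eventually smaller than any fixed power of $d_J$, we conclude:

* On $[T_j,T_j']$, for $j\le J$, the field $v_\beta$ satisfies (4) for level $j$ with background $b_j$.
* On $[T_j',T_{j+1}]$, for $j<J$, we have $\|v_\beta\|_{C^1(B_2)}\lesssim N_j$.
* On $[t_0,T_1]$, we have $\|v_\beta\|_{C^1(B_2)}\lesssim d_1^{1/2}$.

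### 5.4. Mixing and dissipation

Let $\theta_\beta$ solve the transport equation with velocity $v_\beta$ and datum $\theta_0$ at time $t_0$. We propagate a decomposition
$$\theta_\beta=\partial_e\Theta+r,\qquad \operatorname{supp}\Theta\subset B_1,\qquad \|\nabla\Theta\|_\infty\le2,$$
where $\Theta$ is Lipschitz and $e$ is the direction of the next stage. During level $j$ we also require $\|\Theta\|_\infty\le d_j^{20}$. Initially $\Theta=\Theta_0$ and $r=0$.

**One stage.** Work in the frame $(e,ie)$, and take $\Phi$ and $\mathcal G$ from Proposition 3(b). Put
$$\chi=\big(1-d^{-10}\operatorname{dist}(\cdot,\mathcal G)\big)^+,\qquad \Theta^{\rm new}\circ\Phi=-\frac{\chi\,\Theta}{\partial_2\Phi_1}.$$
Since $\det D\Phi=1$,
$$(D\Phi)^{-T}=\begin{pmatrix}\partial_2\Phi_2&-\partial_1\Phi_2\\-\partial_2\Phi_1&\partial_1\Phi_1\end{pmatrix}.$$
The chain rule and Proposition 3(b) give
$$(\nabla\Theta^{\rm new})\circ\Phi=(0,\ \chi\,\partial_1\Theta)+O\big(N^{-5}+d^{-10}\|\Theta\|_\infty\big).$$
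Also $\|(1-\chi)\partial_1\Theta\|_2\lesssim N^{-5/2}$. So the transported scalar equals $\partial_2\Theta^{\rm new}+r^{\rm new}$, where
$$\|\Theta^{\rm new}\|_\infty\le2N^{-5}\|\Theta\|_\infty,$$
$$\|\nabla\Theta^{\rm new}\|_\infty\le\|\nabla\Theta\|_\infty+CN^{-5},\qquad \|r^{\rm new}\|_2\le\|r\|_2+CN^{-5/2}.$$
The support moves by $O(N\tau)$. After changing the sign of $\Theta^{\rm new}$ if necessary, this is the decomposition required for the next stage.

**Between levels.** The flow over $[T_j',T_{j+1}]$ is within $O(N_j^2\tau_j)$ of the identity in $C^1(B_1)$. We transport $\Theta$ by this flow and rotate $e$ through the angle $1/N_j$. This increases $\|\nabla\Theta\|_\infty$ and $\|r\|_2$ by $O(1/N_j)$. The interval $[t_0,T_1]$ is treated in the same way, without rotation.

Level $j$ has $N_j$ stages. The total increase of $\|\nabla\Theta\|_\infty$, of $\|r\|_2$ and of the support radius is therefore $O(\sum_j1/N_j)=O(1/N_1)$. After level $j$,
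$$\|\Theta\|_\infty\le N_j^{-N_j}\le d_{j+1}^{20}.$$
The induction closes for large $N_1$. At the time $t_1=T_J'$ we obtain, uniformly in $\beta$,
$$\theta_\beta(t_1)=\partial_e\Theta+r,\qquad \|\Theta\|_2=O(\nu^\infty),\qquad \|r\|_2\lesssim1/N_1.\tag{28}$$

**Diffusion.** Now let $\beta(t)=\sqrt{2\nu}\,W_{t-t_0}$, where $W$ is a planar Brownian motion. By Itô's formula,
$$\bar\theta(t,x)=\mathbb E\,\theta_\beta(t,x-\beta(t))$$
solves the advection–diffusion equation with drift $v$ and datum $\theta_0$ at time $t_0$. By $L^2$ contraction,
$$\|\theta(t_1)-\bar\theta(t_1)\|_2\le\|\theta(t_0)-\theta_0\|_2\le t_0\big(\|v(0)\|_2\|\nabla\theta_0\|_\infty+\nu\|\Delta\theta_0\|_2\big)\to0.$$

The event $\sup|\beta|\le\nu^{1/4}$ has probability tending to one, and $\|\theta_\beta\|_2=\|\theta_0\|_2$ always. Pair the translate of (28) with $\theta(t_1)$, integrate by parts and take expectations. This gives
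$$\|\theta(t_1)\|_2^2\le O(\nu^\infty)\,\|\nabla\theta(t_1)\|_2+\big(C/N_1+o(1)\big)\|\theta(t_1)\|_2 .$$
The first term tends to zero by (25). Since $\|\theta(t)\|_2$ is nonincreasing, Proposition 7 follows. ∎

### 5.5. Conclusion

For fixed $\nu>0$, planar theory gives a global solution $(v,\theta)$ with datum $u_0$. It is smooth for $t>0$ and satisfies the energy equality. On finite time intervals, $v\in L^2_tH^{1+s_0}_x\subset L^2_tL^\infty_x$, and $\theta$ is bounded. By the Prodi–Serrin criterion, it is the only three-dimensional Leray–Hopf solution with this datum.

For (i), let
$$\mathcal V=\bigcup_J\big\{\nu:(\log N_J)^2\le\log(1/\nu)\le N_J^{1/3}\big\}.$$
On the $J$th interval,
$$\|v_0-v_0^J\|_2\le2/N_{J+1}\le e^{-\sqrt{N_J}}=O(\nu^\infty),$$
so Proposition 7 applies to the fixed datum $u_0$.

For (ii), let $J$ be the largest index with $(\log N_J)^2\le\log(1/\nu)$, and take $u_0^\nu=(v_0^J,\theta_0)$. Condition (24) holds because $(\log N_{J+1})^2\le2N_J$.

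In both cases $\|v(1)\|_2\le2/N_1$, so $\limsup\|u^\nu(1)\|_2\lesssim1/N_1$, while $\|u_0\|_2\gtrsim1$. For large $N_1$,
$$\limsup\|u^\nu(1)\|_2^2\le\varepsilon\|u_0\|_2^2.\tag{29}$$
The energy equality completes the proof. ∎

## 6. Proof of Corollary 2

(a) Let $u_r$ be the convolution of $u=u^\nu$ with the matrix kernel on $\mathbb R^3$
$$\frac53\,\frac{\mathbf 1_{B_r}(y)}{|B_r|}\Big[\hat y\otimes\hat y+\Big(1-\frac{|y|^2}{r^2}\Big)(\mathrm{Id}-\hat y\otimes\hat y)\Big],\qquad \hat y=y/|y|.$$
This kernel has integral $\mathrm{Id}$, bounded $L^1$ norm and total variation $O(1/r)$.

Novack's longitudinal energy balance at scale $r$ [N, §2, Step 2] is a local identity, so it holds on $\Omega$. Integrating it over $[0,1]\times\Omega$ gives
$$\frac54\int_0^1\frac{S_3^\nu}r\,dt=\frac12\int_\Omega u\cdot u_r\,dx\,\Big|_{t=0}^{t=1}+\nu\int_0^1\!\!\int_\Omega\nabla u:\nabla u_r .$$
The last term is $O(\sqrt\nu/r)$, by the energy inequality. By (29), the term at $t=1$ has modulus at most $C\varepsilon\|u_0\|_2^2+o(1)$. The data converge strongly, so the contribution from $t=0$ tends to $-\frac12\|u_0\|_2^2$ as $\nu,r\to0$. Theorem 1 now gives (a).

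(b) The energy bound and the equation give a subsequence converging in $C_w([0,1];L^2)$. Fix a disc and a time $\bar t<1$. For $t\le\bar t$, all but a fixed finite number of levels satisfy (27) on that disc. The remaining levels have vorticity bounded in $L^1\cap L^\infty$, uniformly in $\nu$.

By (26), for $t_0\le t\le\bar t$ the field $v$ is therefore a uniformly $C^{1/2}$ field on the disc, plus an error tending uniformly to zero. Hence $v$ converges strongly in $L^2_{\rm loc}([0,1)\times\mathbb R^2)$. The nonlinearity involves only the products $v\otimes v$ and $v\theta$, so it passes to the limit. The energy bound at time $1$ follows from (29) by weak lower semicontinuity. ∎

## References

[AV] S. Armstrong, V. Vicol, *Anomalous diffusion by fractal homogenization*, Ann. PDE 11 (2025).

[BCCDS] E. Bruè, M. Colombo, G. Crippa, C. De Lellis, M. Sorella, *Onsager critical solutions of the forced Navier–Stokes equations*, arXiv:2212.08413.

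[BD] E. Bruè, C. De Lellis, *Anomalous dissipation for the forced 3D Navier–Stokes equations*, Comm. Math. Phys. 400 (2023).

[BSW] J. Burczak, L. Székelyhidi Jr., B. Wu, *Anomalous dissipation and Euler flows*, arXiv:2310.02934.

[C] A. Cheskidov, *Dissipation anomaly and anomalous dissipation in incompressible fluid flows*, preprint (2023).

[CCS] M. Colombo, G. Crippa, M. Sorella, *Anomalous dissipation and lack of selection in the Obukhov–Corrsin theory of scalar turbulence*, Ann. PDE 9 (2023).

[CP] A. Cheskidov, Q. Peng, *Anomalous dissipation at Onsager-critical regularity*, arXiv:2512.24568.

[Da] C. Darwin, *Note on hydrodynamics*, Proc. Cambridge Philos. Soc. 49 (1953).

[DEIJ] T. Drivas, T. Elgindi, G. Iyer, I.-J. Jeong, *Anomalous dissipation in passive scalar transport*, Arch. Ration. Mech. Anal. 243 (2022).

[Dr] T. Drivas, *Mathematical theorems on turbulence*, arXiv:2601.09619.

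[EL] T. Elgindi, K. Liss, *Norm growth, non-uniqueness, and anomalous dissipation in passive scalars*, Arch. Ration. Mech. Anal. 248 (2024).

[HPZZ] M. Hofmanová, U. Pappalettera, R. Zhu, X. Zhu, *Kolmogorov 4/5 law for the forced 3D Navier–Stokes equations*, arXiv:2304.14470.

[JS] C. J. P. Johansson, M. Sorella, *Anomalous dissipation via spontaneous stochasticity with a two-dimensional autonomous velocity field*, arXiv:2409.03599.

[JY] I.-J. Jeong, T. Yoneda, *Vortex stretching and enhanced dissipation for the incompressible 3D Navier–Stokes equations*, Math. Ann. 380 (2021).

[L] C. Li, *An annular spiral construction for anomalous dissipation in the forced Navier–Stokes equations*, arXiv:2611.29458.

[McD] C. McDiarmid, *On the method of bounded differences*, Surveys in Combinatorics (1989).

[Me] D. Meyer, *Long time confinement of multiple concentrated vortices*, arXiv:2506.01477.

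[MP] C. Marchioro, M. Pulvirenti, *Vortices and localization in Euler flows*, Comm. Math. Phys. 154 (1993).

[N] M. Novack, *Scaling laws and exact results in turbulence*, arXiv:2310.01375.

[R] B. A. Rogozin, *An estimate for concentration functions*, Theory Probab. Appl. 6 (1961).
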